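\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\Pin}{\mathrm{Pin}(2)}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\title{An exotic diffeomorphism of the 4-sphere by counting monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Kang, Park, and Taniguchi that every
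smooth $\mathbb F_2$-homology $4$-sphere has an exotic diffeomorphism, and that
its space of positive scalar curvature metrics is empty or disconnected. We count
$\Pin$-orbits of monopoles modulo $2$ and reduce the count to one quaternionic
equation. The proof uses no stable homotopy theory, no real Seiberg--Witten
theory, and no gluing theorem.
\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism of a $4$-manifold is \emph{exotic} if it can be joined to the
identity through homeomorphisms but not through diffeomorphisms. The first
examples are due to Ruberman \cite{Rub98}, who went on to use one-parameter
Seiberg--Witten theory to find $4$-manifolds $X$ for which the space
$\mathcal R_+(X)$ of positive scalar curvature (psc) metrics is disconnected
\cite{Rub01}. Later developments are surveyed in \cite{Kon26}.

For $S^4$, Lin and Mukherjee \cite{LM25} showed that the $S^1$-equivariant
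families Bauer--Furuta invariant of a diffeomorphism always vanishes, and that
the $\Pin$-equivariant invariant has just one possible nonzero value. An exotic
diffeomorphism of $S^4$, detected by pseudo-isotopy theory, was announced in
\cite{GGH25}. Kang, Park, and Taniguchi recently realized the nonzero value of
Lin and Mukherjee and obtained the following theorem.

\begin{thm}[{\cite[Theorem~1.1]{KPT26}}]\label{thm: main}
Every smooth $\mathbb F_2$-homology $4$-sphere $X$ has an exotic diffeomorphism,
and $\mathcal R_+(X)$ is empty or disconnected.
\end{thm}

In particular $\mathcal R_+(S^4)$ is disconnected. This was known for $S^{8k}$
and $S^{8k+1}$, $k\geq1$, by work of Hitchin \cite{Hit74}, whereas
$\mathcal R_+(S^3)$ is contractible \cite{BK19}.

The purpose of this paper is to give a simpler proof of Theorem~\ref{thm: main}.
We establish it in the following slightly more general form.

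\begin{thm}\label{thm: spin}
Let $X$ be a closed connected spin $4$-manifold with $b_1(X)=b_2(X)=0$. There is
a diffeomorphism $f$ of $X$, supported in a smooth $4$-ball, such that:
\begin{itemize}
\item $f$ is not smoothly isotopic to the identity;
\item for every psc metric $g$ on $X$, the metrics $g$ and $f^*g$ lie in
different components of $\mathcal R_+(X)$.
\end{itemize}
\end{thm}

The only earlier proof of Theorem~\ref{thm: main} that we know is the one in
\cite{KPT26}.\footnote{Exotic $4$-spheres have since been announced, partly by
gauge-theoretic methods; see the account in \cite{Ver26}. We have not seen those
preprints and use nothing from them.} It starts from the equivariant stable
homotopy computation of \cite{LM25}. Through the tom Dieck splitting and
equivariant transfers, it expresses the invariant of a branched covering
involution in terms of Miyazawa's real Seiberg--Witten degree \cite{Miy23}. The
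surgery formula of \cite{MPT25} moves this degree to a $T^3$-bundle over the
circle, where it is computed in a Kuranishi chart. Finally, the connected sum
argument for families in \cite{Lin23} carries the result from $S^4$ to $X$.

We keep the $T^3$-bundle and dispense with the theories around it. To a spin
bundle $\cZ\to S^1$ of rational homology $4$-spheres we assign a number
$\nu(\cZ)\in\Z_2$. It is the parity of the number of $\Pin$-orbits of solutions
of unit norm that occur as an invertible Dirac operator is deformed to the
Seiberg--Witten map with a large coupling constant. It vanishes if $\cZ$ is
trivial or has a fiberwise psc metric.

Our example comes from a Cappell--Shaneson matrix $A$ and the commuting matrix
$I-2A$. These define a circle of $T^3$-bundles $N_t$, and two surgeries turn
$N_t\sqcup X$ into $X$. A Hardy inequality shows that spinors do not concentrate
in the surgery necks when these are thin. We use this only to show that certain
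equations have \emph{no} solutions, so no solution ever has to be glued. In this
way the Seiberg--Witten map is deformed, without meeting a zero, to the direct sum
of a linear isomorphism and a cubic map $\HH\to\HH$. The remaining count is done
by hand and gives one orbit.

Besides textbook analysis and differential topology, the proof has one input,
which \cite{KPT26} also uses: the Cappell--Shaneson spheres of $A$ are standard
(Theorem~\ref{thm: standard}). We do not reprove the results of \cite{KPT26} on
homotopy $K3$ surfaces or on $\pi_k\mathcal R_+(S^4)$ for $k\geq1$.

\subsection*{Earlier ideas used in the proof}
The choice of the $T^3$-bundle is due to Kang, Park, and Taniguchi.
Proposition~\ref{prop: constant} is a variant of their analysis in
\cite[Section~4.4]{KPT26}, and our cubic map extends their Kuranishi map from a
real plane to $\HH$. Finite-dimensional models of this kind on $T^3$ go back to
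\cite{MMS97}. The number $\nu$ combines Ruberman's one-parameter counts with the
insight of \cite{LM25} that the $\Pin$-symmetry is essential. We expect it to
equal the Lin--Mukherjee invariant, but neither prove nor need this. Working with
unit spinors and a coupling constant is a form of the blow-up of \cite{KM07}.
That scalar curvature keeps spinors out of a surgery region is an idea of B\"ar
and Dahl \cite{BD02}, building on \cite{GL80}; see also \cite{ADH09}.

\subsection*{Organization}
Section~\ref{sec: invariant} defines $\nu$ and proves the vanishing statements.
Section~\ref{sec: torus} solves the monopole equations on the $T^3$-bundles.
Section~\ref{sec: surgery} constructs $f$ and treats the thin necks.
Section~\ref{sec: proof} computes $\nu$ and proves the theorems.

\subsection*{Notation}
We write $S^1=\R/\Z$, $(e_0,e_1,e_2,e_3)=(1,\qi,\qj,\qk)$, and
$\Pin=U(1)\cup\qj U(1)\subset\HH$. Forms and inner products are real, and
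$\|\cdot\|$ is the $L^2$ norm. Constants $C$ may change from line to line.

\section{A mod $2$ invariant of bundles over the circle}\label{sec: invariant}

\subsection{The monopole equations}
On a closed Riemannian spin $4$-manifold, the spinor bundles $S^\pm$ are right
$\HH$-line bundles and the Dirac operator $D\colon\Gamma(S^+)\to\Gamma(S^-)$ is
$\HH$-linear. A spin lift of a positive orthonormal coframe
$(\theta^1,\theta^2,\theta^3,\theta^0)$ identifies $S^\pm$ and the cotangent
bundle locally with $\HH$. Here $\theta^m$ corresponds to $e_m$, and Clifford
multiplication $S^+\to S^-$ is left multiplication. For a $1$-form $a$ and a
positive spinor $\psi$, put
\[
\nabla_a\psi=\nabla\psi+a\otimes\psi\qi,\quad
D_a\psi=D\psi+a\psi\qi,\quad
d^+a=\sum_{l<m}(da)_{lm}\bar e_le_m,\quad
\mu(\psi)=\psi\qi\bar\psi .
\]
The last two expressions are sections of $\Lambda^+$, identified locally with
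$\operatorname{Im}\HH$. With this normalization $\|d^+a\|=\|da\|$ and
$|\mu(\psi)|=|\psi|^2$. A gauge transformation $u$, locally $e^{\qi\chi}$, sends
$(a,\psi)$ to $(a-d\chi,\psi u)$. The Weitzenb\"ock formula reads
\begin{equation}\label{eq: weitzenbock}
\langle D_a^*D_a\psi,\psi\rangle=\langle\nabla_a^*\nabla_a\psi,\psi\rangle
+\tfrac14\scal|\psi|^2+\langle d^+a,\mu(\psi)\rangle .
\end{equation}
Its integral extends to $a,\psi\in L^2_1\subset L^4$ by density. If
$d^+a=r\mu(\psi)$ with $r\in\R$, we obtain
\begin{equation}\label{eq: energy}
\|D_a\psi\|^2=\|\nabla_a\psi\|^2+\tfrac14\int\scal|\psi|^2+r\|\psi\|_{L^4}^4 .
\end{equation}

Recall that if $\beta$ and $\eta$ are smooth, every $L^2_1$ solution of $d^*a=0$,
$d^+a=r\mu(\psi)+\eta$, $D_a\psi+\beta\psi=0$ is smooth.\footnote{Put
$v=(a,\psi)$. A parametrix $T$ of order $-1$ gives $v=T\Gamma(v,v)$ modulo smooth
sections, with $\Gamma$ pointwise bilinear. Write $v=v_1+v_2$ with $v_1$ smooth
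and $v_2$ small in $L^4$. Then $T\Gamma(v_2,\cdot)$ is a contraction on both
$L^4$ and $L^{12}$, and $v-T\Gamma(v_2,v)\in L^4_1\subset L^{12}$. So
$v\in L^{12}$, hence $v\in L^6_1\subset C^0$, and the usual bootstrap applies.}

On a rational homology $4$-sphere, $D$ has index zero, and $d^+$ is an isomorphism
from the coclosed $L^2_1$ forms onto $L^2(\Lambda^+)$. Let $a_\psi$ be the
coclosed solution of $d^+a_\psi=\mu(\psi)$, and set
\[
c(\psi)=a_\psi\psi\qi .
\]
This is a continuous cubic map $L^4\to L^2$. It is $\Pin$-equivariant because
$\mu(\psi\qj)=-\mu(\psi)$. At each $\psi\in L^2_1$ its derivative is a compact
operator $L^2_1\to L^2$, because multiplication by a fixed $L^4$ function is
compact.

\subsection{The count}
Let $\cZ\to S^1$ be a smooth bundle whose fibers $Z_t$ are rational homology
$4$-spheres, with a spin structure on the vertical tangent bundle. We identify the
spinor bundles of all fiberwise metrics with those of a reference metric in the
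usual way.

A \emph{parameter} is a triple $p=(g,r,P)$. Here $g$ is a fiberwise metric,
$r\geq0$, and $P\colon L^2(S^+)\to L^2(S^-)$ is a smooth $\Pin$-equivariant map of
Hilbert bundles over $S^1$ that is polynomial of degree at most three on each
fiber. Let $\cS$ be the bundle of pairs $(t,\psi)$ with $\psi\in L^2_1(Z_t;S^+)$
and $\|\psi\|=1$. The \emph{zeros} of $p$ are the zeros on $\cS$ of
\begin{equation}\label{eq: map}
D\psi+rc(\psi)+P(\psi).
\end{equation}
This is a smooth Fredholm section of index zero over $\cS$, on which $\Pin$ acts
freely. We call $p$ \emph{empty} if it has no zeros, and \emph{linear} if $r=0$
and $P$ is $\HH$-linear. We call $p$ \emph{large} if
\[
r>\sup_{(t,\psi)\in\cS}\vol(Z_t)\bigl(\|P(\psi)\|^2+\max|\scal|\bigr).
\]
Large parameters are empty, by \eqref{eq: energy} with $a=ra_\psi$ and the
inequality $1\leq\vol(Z_t)\|\psi\|_{L^4}^4$.

\begin{lem}\label{lem: compact}
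A smooth family of parameters over a compact manifold has a compact set of zeros.
\end{lem}

\begin{proof}
Let $(t_n,\psi_n)$ be zeros of members $(g_n,r_n,P_n)$ of the family. We may
assume that $t_n$ and the parameters converge. Put $a_n=r_na_{\psi_n}$ and
$\varphi_n=r_n^{1/4}\psi_n$. Since $D_{a_n}\psi_n=-P_n(\psi_n)$ is bounded in
$L^2$, \eqref{eq: energy} bounds $\varphi_n$ in $L^4$. Therefore
\begin{equation}\label{eq: compact}
D\psi_n=-r_n^{1/4}c(\varphi_n)-P_n(\psi_n)
\end{equation}
is bounded in $L^2$. Along a subsequence, $\psi_n$ and $a_n$ converge weakly in
$L^2_1$ and strongly in $L^2$, and the limit is a zero.

In \eqref{eq: energy}, the left side and the curvature term now converge to their
values at the limit. The other two terms are weakly lower semicontinuous, so each
of them does the same. Thus $\varphi_n$ converges weakly in $L^4$ without loss of
norm, and hence strongly. By \eqref{eq: compact}, $\psi_n$ converges in $L^2_1$.
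\end{proof}

\begin{lem}\label{lem: transverse}
Consider a smooth family of parameters over $[0,1]^\ell$ whose section
\eqref{eq: map} is transverse to zero at all zeros over the boundary. It can be
made transverse everywhere by adding to $P$ a family of $\HH$-linear operators
that vanishes over the boundary.
\end{lem}

\begin{proof}
The zeros where transversality fails form a compact set over the interior. Given
a unit spinor $\psi$ and any $\phi\in L^2(S^-)$, some $\HH$-linear operator of
rank one sends $\psi$ to $\phi$. Using cutoffs in $t$ and in the cube, we find
finitely many families of such operators whose values span the cokernel at every
zero. Treat their coefficients as additional variables. By
Lemma~\ref{lem: compact}, the enlarged section is transverse to zero where the
coefficients are small. Now apply Sard's theorem.
\end{proof}

The zeros of a transverse family over $[0,1]^\ell$ form a compact $\ell$-manifold
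with a free $\Pin$-action. Given empty parameters $p$ and $p'$, join them by a
transverse path, and let $\Delta(p,p')\in\Z_2$ be the number of $\Pin$-orbits of
zeros along it. The set of parameters is convex, so two such paths are related by
a transverse homotopy with fixed endpoints. Its zero set modulo $\Pin$ is a compact
$1$-manifold bounded by the two sets of orbits. Hence $\Delta$ is well defined, and
\[
\Delta(p,p'')=\Delta(p,p')+\Delta(p',p'').
\]

Lemma~\ref{lem: transverse} preserves linearity, and $\mathrm{Sp}(1)$ acts freely
on the zeros of a linear family. So a transverse linear family with $\ell<3$ has no
zeros. It follows that empty linear parameters exist, and that $\Delta$ vanishes on
any two of them. It also vanishes on any two large parameters, since these are
joined through large parameters: increase $r$, change $(g,P)$, and decrease $r$.
The following definition is therefore independent of choices.

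\begin{defn}
Set $\nu(\cZ)=\Delta(p,p')$, where $p$ is empty and linear and $p'$ is large.
\end{defn}

\subsection{Vanishing}

\begin{lem}\label{lem: generic}
Let $X$ be a Riemannian spin rational homology $4$-sphere. There is a smooth
$1$-form $\beta$ such that, for every $r\in\R$, the only $L^2_1$ solution of
$D\psi+rc(\psi)+\beta\psi=0$ is $\psi=0$.
\end{lem}

\begin{proof}
Rescaling $\psi$ only changes $r$, so it suffices to consider unit spinors. Let
$\beta$ range over a separable Banach space of smooth $1$-forms that is dense in
$L^2$. We claim that the left side, as a function of $(\beta,r,\psi)$ with
$\|\psi\|=1$, is transverse to zero.

At a zero, $\psi$ and $a=ra_\psi$ are smooth. Let $\phi\in L^2(S^-)$ be orthogonal
to the image of the derivative. Varying $\beta$ gives $\phi\bar\psi=0$, so $\phi$
vanishes on the nonempty open set where $\psi\neq0$. The derivative in a direction
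$\dot\psi\perp\psi$ is $(D_a+\beta)\dot\psi$ plus a term that vanishes wherever
$\psi$ does. Since also $(D_a+\beta)\psi=0$, we get $(D_a+\beta)^*\phi=0$. By unique
continuation \cite{Aro57}, $\phi=0$. This proves the claim.

The index in $(r,\psi)$ is zero. By the Sard--Smale theorem \cite{Sma65}, the set
of zeros $(r,\psi)$ is discrete for generic $\beta$. As $U(1)$ acts freely on it,
it is empty.
\end{proof}

\begin{prop}\label{prop: vanishing}
If $\cZ$ has a fiberwise psc metric, or is trivial as a smooth bundle, then
$\nu(\cZ)=0$.
\end{prop}

\begin{proof}
If $g$ is fiberwise psc, then $(g,r,0)$ is empty for all $r\geq0$ by
\eqref{eq: energy}. If $\cZ=X\times S^1$, its spinor bundles come from a spin
structure on $X$, with monodromy $\pm1$. For a constant metric $g$ and $\beta$ as
in Lemma~\ref{lem: generic}, the parameter $(g,r,\beta)$ is then empty for all
$r\geq0$. In both cases a path of empty parameters joins a linear one to a large
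one.
\end{proof}

\section{Monopoles on Cappell--Shaneson mapping tori}\label{sec: torus}

\subsection{A circle of mapping tori}
Let
\[
A=\begin{pmatrix}0&1&0\\0&1&1\\1&0&5\end{pmatrix},\qquad B=I-2A .
\]
The characteristic polynomial $x(x-1)(x-5)-1$ of $A$ takes the values
$-1,\frac18,-1$ at $0,\frac12,1$. Thus $A,B\in SL_3(\Z)$, and the eigenvalues of
$A$ satisfy $0<\alpha_1<\frac12<\alpha_2<1<\alpha_3$. Setting $k_m=\log\alpha_m$,
we have
\[
k_1,k_2<0<k_3,\qquad k_1+k_2+k_3=0 .
\]
The signs of the eigenvalues $1-2\alpha_m$ of $B$ form the matrix
$R=\operatorname{diag}(1,-1,-1)$.

Let $\cN$ be the quotient of $\R^2\times T^3$ by
\[
(s+1,t,y)\sim(s,t,Ay),\qquad (s,t+1,y)\sim(s,t,By).
\]
The coordinate $t$ makes $\cN$ a bundle over $S^1$. Its fiber $N_t$ is the mapping
torus of $A$, and contains the circle $\gamma=\{y=0\}$. Neither $A$ nor
$\Lambda^2A$ has the eigenvalue $1$, so $H^1(N_t;\R)=\R[ds]$ and $H^2(N_t;\R)=0$.
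Surgery on $\gamma$ produces the homotopy spheres of Cappell and Shaneson
\cite{CS76}. The next theorem is due to Aitchison and Rubinstein \cite{AR84} for
one framing and to Akbulut \cite{Akb10} for the other. Both cases are proved in
\cite[Example~3.1(a)]{Gom10}, where $A$ is called $A_4$.

\begin{thm}\label{thm: standard}
Surgery on $\gamma\subset N_t$, with either framing, gives a manifold
diffeomorphic to $S^4$.
\end{thm}

Let $y_1,y_2,y_3$ be coordinates on $\R^3$ for an eigenbasis of $A$. For
$\delta>0$, give $N_t$ the metric, orientation, and spin structure defined by the
global coframe
\[
\theta^0=ds,\qquad \theta^m=\delta\,\alpha_m^s\,|1-2\alpha_m|^t\,dy_m
\quad(m=1,2,3).
\]
Spinors and $1$-forms on $N_t$ become $\HH$-valued functions. As $t$ increases by
$1$, the coframe changes by $R$, which is conjugation by $\qi$. We give $\cN$ the
vertical spin structure whose monodromy on $S^\pm$ is left multiplication by $\qi$.

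Let $E_0,\dots,E_3$ be the dual frame. Its only nonzero brackets are
$[E_0,E_m]=-k_mE_m$. Hence $\scal=-\sum k_m^2$, and the spin connection on $S^+$
is $\nabla_{E_0}=\partial_s$, $\nabla_{E_m}=E_m-\frac12k_me_m$. Let
$D'=\sum_{m=1}^3e_mE_m$, and define a real-linear map $K\colon\HH\to\HH$ by
$Ke_0=0$ and $Ke_m=k_me_m$. Using $\sum k_m=0$, we find
\begin{equation}\label{eq: operators}
D=\partial_s+D',\qquad -d^*+d^+=\partial_s-D'+K .
\end{equation}
In particular, $D$ annihilates constants, and a constant $1$-form $b$ satisfies
$d^*b=0$ and $d^+b=Kb$.

\subsection{All solutions are constant}
Call a $1$-form $a$ on $N_t$ \emph{normalized} if $d^*a=0$ and the mean of its
$ds$-component lies in $[-\pi,\pi]$.

\begin{prop}\label{prop: constant}
For small $\delta$ the following holds for all $t$, all $r\geq0$, and all constants
$\eta\in\operatorname{Im}\HH$ with $|\eta|\leq1$. If $a$ is normalized,
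$\psi\neq0$, and $(a,\psi)\in L^2_1$ solves
\[
D_a\psi=0,\qquad d^+a=r\mu(\psi)+\eta
\]
on $N_t$, then $a=0$ and $\psi$ is constant.
\end{prop}

\begin{proof}
The solution is smooth. Constants below are independent of $\delta,t,r,\eta$ and
the solution. Evaluating \eqref{eq: weitzenbock} at a maximum of $|\psi|$ gives
$r\|\psi\|_{L^\infty}^2\leq C$.

Write a function on $N_t$ as $\phi=\phi^\circ+\phi^\perp$, where $\phi^\circ(s)$ is
its mean over $T^3$. The operators in \eqref{eq: operators} respect this orthogonal
splitting. Let $a^\circ=h+v$, with $h$ real and $v$ imaginary. Averaging the
equations for $a$ gives
\begin{equation}\label{eq: average}
\dot h=0,\qquad \dot v+Kv=r\mu(\psi)^\circ+\eta ,
\end{equation}
where a dot denotes $d/ds$. Thus $|h|\leq\pi$. Evaluating at the extrema of the
components of $v$ gives $|v|\leq C$.

We next show that $\psi^\perp$ and $a^\perp$ vanish. Integration by parts gives
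\[
\|(\partial_s\pm D')\phi\|^2
=\|\partial_s\phi\|^2+\|D'\phi\|^2
\pm\int\Bigl\langle\phi,\sum_m k_me_mE_m\phi\Bigr\rangle
\geq\|D'\phi\|\bigl(\|D'\phi\|-C\|\phi\|\bigr),
\]
since $\|D'\phi\|^2=\sum_{m\geq1}\|E_m\phi\|^2$. If $\phi^\circ=0$, the Poincar\'e
inequality on the tori gives $\|\phi\|\leq C\delta\|D'\phi\|$. So
$\|(\partial_s\pm D')\phi\|\geq\Lambda\|\phi\|$ for such $\phi$, where
$\Lambda\to\infty$ as $\delta\to0$. We apply this to the equations
\[
(\partial_s+D')\psi^\perp=-a^\circ\psi^\perp\qi-(a^\perp\psi)^\perp\qi,\qquad
(\partial_s-D')a^\perp=-Ka^\perp+r\bigl(\mu(\psi)-\mu(\psi^\circ)\bigr)^\perp
\]
and obtain
\[
(\Lambda-C)\|\psi^\perp\|\leq\|\psi\|_{L^\infty}\|a^\perp\|,\qquad
(\Lambda-C)\|a^\perp\|\leq2r\|\psi\|_{L^\infty}\|\psi^\perp\| .
\]
As $r\|\psi\|_{L^\infty}^2\leq C$, both $\psi^\perp$ and $a^\perp$ vanish when
$\delta$ is small.

The Dirac equation is now $\dot\psi=-(h+v)\psi\qi$, which implies
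$\frac{d}{ds}\mu(\psi)=2|\psi|^2v$. Differentiating \eqref{eq: average} gives
$\ddot v+K\dot v=2r|\psi|^2v$. Pair this with $v$ and integrate over the circle.
Since $K$ is symmetric,
\[
\int|\dot v|^2+2r\int|\psi|^2|v|^2=0 .
\]
So $v$ is constant, and then $0=\int\frac{d}{ds}\mu(\psi)=2v\int|\psi|^2$ gives
$v=0$. Finally, $\psi(s)=\psi(0)e^{-\qi hs}$ has period $1$ and $|h|\leq\pi$, so
$h=0$.
\end{proof}

We fix such a $\delta$ from now on.

\section{Monopoles under surgery}\label{sec: surgery}

\subsection{Construction of the diffeomorphism}
Let $X$ be as in Theorem~\ref{thm: spin}. Fix a metric on $X$ and a form $\beta$ as
in Lemma~\ref{lem: generic}. Put $M_t=N_t\sqcup X$ and denote its metric by $g$. We
perform two fiberwise surgeries on this family.

The first is along $\gamma$. The functions $s$ and
$x_m=\delta\alpha_m^s|1-2\alpha_m|^ty_m$ identify a neighborhood of $\gamma$ with a
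tube $S^1\times\{|x|\leq\rho_0\}$, with monodromy $(s,x)\mapsto(s,Rx)$ in $t$.
Rotating $x$ by the angle $2\pi s$ about the first axis changes the framing and
keeps this monodromy. The spin structure of $N_t$ extends over the surgery for one
of these two framings, and we use the coordinates of that one.

The second surgery is a connected sum with $X$. Choose a point of $X$ and a section
of $\cN\to S^1$ that avoids $\gamma$, for instance $s=0$ with $y$ of order two in
$T^3$. The vertical tangent bundle is trivial along the section. After decreasing
$\rho_0$, normal coordinates give two more tubes $\{|x|\leq\rho_0\}\subset\R^4$,
with trivial monodromy, along which we form the oriented connected sum.

Call the resulting bundle $\cZ$. Its fiber consists of a piece of $N_t$, to which a
cap $D^2\times S^2$ and a punctured $X$ are attached along connected hypersurfaces.
So the vertical spin structure of $\cN$ extends over $\cZ$, once we choose the signs
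of the spin monodromy on the two attached pieces to match.

By Theorem~\ref{thm: standard}, the first surgery turns $\cN$ into an $S^4$-bundle.
Removing the ball around the section leaves a $D^4$-bundle that is trivialized near
its boundary. Therefore \emph{$\cZ$ is the mapping torus of a diffeomorphism $f$ of
$S^4\#X\cong X$ that is supported in a smooth $4$-ball.}

\subsection{Metrics with thin necks}
On each of the three tubes let $\rho=|x|$, and let $g_0$ be the flat metric
$ds^2+|dx|^2$ or $|dx|^2$. The smooth tensor $g-g_0$ vanishes at $x=0$. Near
$\gamma$ this follows from the formula $\theta^m=dx_m-k_mx_m\,ds$, valid before the
rotation.

Let $\epsilon>0$ be small. Choose a smooth function $w(\rho)$ with
\[
w=\epsilon\ \text{ for }\rho\leq0,\qquad
w=\rho\ \text{ for }\rho\geq2\epsilon,\qquad 0\leq w'\leq1 .
\]
Fix a cutoff $\zeta\colon\R\to[0,1]$ equal to $0$ on $(-\infty,2]$ and to $1$ on
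$[4,\infty)$. Delete the core of each tube and prolong its radial coordinate to
$[-\rho_0,\rho_0]$. On the resulting neck use the metric
\begin{equation}\label{eq: metric}
ds^2+d\rho^2+w^2g_{S^q}+\zeta(\rho/\epsilon)(g-g_0).
\end{equation}
Here $q=2$ for $\gamma$, while for the two points $q=3$ and $ds^2$ is omitted. Join
the two ends $S^3$. Close the end $S^1\times S^2$ with
$(D^2\times S^2,\,g_{D^2}+\epsilon^2g_{S^2})$, where $g_{D^2}$ is a fixed metric
with a cylindrical collar of circumference $1$.

This defines a fiberwise metric $g_\epsilon$ on $\cZ$, of uniformly bounded volume.
Extend $\rho$, and with it $w$, by setting $\rho=\rho_0$ outside the tubes and
$\rho=-\rho_0$ on the cap. Then $(Z_t,g_\epsilon)$ and $(M_t,g)$ agree on
$\{\rho\geq4\epsilon\}$.

\begin{lem}\label{lem: hardy}
There is a constant $C$, independent of $t$ and $\epsilon$, such that on
$(Z_t,g_\epsilon)$
\[
\|\nabla_a\psi\|^2+\|\psi/w\|^2+r\|\psi\|_{L^4}^4
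\leq C\bigl(\|D_a\psi\|^2+\|\psi\|^2\bigr)
\]
whenever $a,\psi\in L^2_1$, $r\geq0$, and $d^+a=r\mu(\psi)$.
\end{lem}

\begin{proof}
For any vector field $Y$, integration by parts turns \eqref{eq: energy} into
\[
\|D_a\psi\|^2=\|\nabla_a\psi+Y\otimes\psi\|^2+\int V|\psi|^2+r\|\psi\|_{L^4}^4,
\qquad V=\tfrac14\scal+\dv Y-|Y|^2 .
\]
It suffices to find $Y$ with $|Y|\leq C/w$ and
\begin{equation}\label{eq: potential}
V\geq\frac1{4w^2}-\frac Cw ,
\end{equation}
because the right side is at least $\frac1{8w^2}-2C^2$. Fix a cutoff
$0\leq\chi\leq1$ that is supported in $(-\rho_0,\rho_0)$ and equals $1$ on
$[-\rho_0/2,\rho_0/2]$. Take
\[
Y=\chi(\rho)\,\frac{qw'-1}{2w}\,\partial_\rho .
\]
Where $\rho\geq\rho_0/2$, both $V$ and $1/w$ are uniformly bounded. Where
$\rho\leq-\rho_0/2$, we have $\scal\geq2\epsilon^{-2}-C$,
$|\dv Y|\leq C/\epsilon$, and $|Y|\leq1/(2\epsilon)$. So \eqref{eq: potential}
holds in these regions.

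Where $|\rho|\leq\rho_0/2$, first omit the last term of \eqref{eq: metric}. Then
\[
\scal=-2q\frac{w''}{w}+q(q-1)\frac{1-w'^2}{w^2},\qquad
\dv Y=\frac{qw''}{2w}+\frac{(q-1)w'(qw'-1)}{2w^2}.
\]
The terms in $w''$ cancel in $V$, leaving
\[
4w^2V=q(q-1)-1+2w'-qw'^2\geq1 .
\]
The omitted term is supported where $w=\rho$. In the coordinates $(s,x)$ it is
$O(\rho)$, its first derivatives are $O(1)$, and its second derivatives are
$O(1/\rho)$, uniformly in $t$ and $\epsilon$. It therefore changes each of the three
terms of $V$ by $O(1/w)$.
\end{proof}

\subsection{Convergence}
Let $\kappa=\zeta(\rho/2\epsilon)$, a cutoff supported in
$\{\rho\geq4\epsilon\}$. The cores have codimension at least three, so
\begin{equation}\label{eq: capacity}
\|d\kappa\|^2=O(\epsilon).
\end{equation}
Put $M_t^*=\{\rho>0\}\subset M_t$. Suppose that $T$ is a first-order operator with
smooth coefficients, that $\phi,\phi'\in L^2(M_t)$, and that $T\phi=\phi'$ weakly on
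$M_t^*$. Multiplying test sections by $\kappa$ and using \eqref{eq: capacity} shows
that $T\phi=\phi'$ on all of $M_t$. We refer to this as \emph{removing the cores}.

We transfer sections from $Z_t$ to $M_t$ by restricting to
$\{\rho\geq4\epsilon\}$ and extending by zero. We identify the $M_t$ for
$t\in[0,1]$ by a trivialization that preserves the tube coordinates. A $1$-form on
$M_t$ is \emph{normalized} if it is normalized on $N_t$ and coclosed on $X$.

\begin{prop}\label{prop: limit}
Let $\epsilon_n\to0$, $t_n\to t$, and $r_n\geq0$. Let $\psi_n\in L^2_1$ be spinors
of unit $L^2$ norm on $(Z_{t_n},g_{\epsilon_n})$, put $a_n=r_na_{\psi_n}$, and
suppose that $\|D_{a_n}\psi_n\|$ is bounded. After passing to a subsequence, $r_n$
has a finite limit $r$, and there are $U(1)$-valued functions $u_n$ and a pair
$(a,\psi)\in L^2_1(M_t)$ such that:
\begin{itemize}
\item $\psi_nu_n\to\psi$ strongly and $(D_{a_n}\psi_n)u_n\to D_a\psi$ weakly in
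$L^2(M_t)$;
\item $\|\psi\|=1$, $a$ is normalized, and $d^+a=r\mu(\psi)$.
\end{itemize}
If all $r_n$ are zero, we can take $u_n=1$ and $a=0$.
\end{prop}

\begin{proof}
We pass to subsequences freely. Lemma~\ref{lem: hardy} bounds
$\|\nabla_{a_n}\psi_n\|$, $\|\psi_n/w\|$, and $r_n\|\psi_n\|_{L^4}^4$. Since the
volumes are bounded, so is $r_n$, and we may assume that $r_n\to r$. It follows
that $\|da_n\|^2=r_n^2\|\psi_n\|_{L^4}^4$ is bounded.

\emph{The connections.} This step is unnecessary if all $r_n$ are zero. The forms
$da_n$ have a weak limit in $L^2(M_t)$, which is closed, by removing the cores. As
$H^2(M_t;\R)=0$, the limit is $da'$ for a coexact $a'\in L^2_1$.

On the compact manifold with boundary $U_j=\{\rho\geq1/j\}$, Hodge theory
\cite{Sch95} gives a bounded linear right inverse of $d$ from the exact $2$-forms in
$L^2$ to the $1$-forms in $L^2_1$. It is compact as a map into $L^2$. Since
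$d(a_n-a')\to0$ weakly, $a_n-a'$ is the sum of a closed $L^2_1$ form on $U_j$ and a
form tending to zero in $L^2(U_j)$. For large $j$ we have $H^1(U_j;\R)=\R[ds]$, so a
gauge transformation on $U_j$ changes the closed form to $h_n\,ds$ with
$|h_n|\leq\pi$.

Let $j=j(n)$ tend to infinity slowly enough, let $u_n$ be the corresponding gauge
transformation, extended by $1$ outside $U_{j(n)}$, and assume that $h_n\to h$.
After applying $u_n$, we have $a_n\to a$ in $L^2_{\mathrm{loc}}(M_t^*)$, where
$a=a'+h\,ds$ is normalized.

\emph{The spinors.} We work in this gauge. By Kato's inequality, $|\psi_n|$ is
locally bounded in $L^2_1\subset L^4$ on $M_t^*$. Thus
$\nabla\psi_n=\nabla_{a_n}\psi_n-a_n\otimes\psi_n\qi$ is locally bounded in
$L^{4/3}$. By Rellich's theorem $\psi_n$ converges to some $\psi$ in
$L^1_{\mathrm{loc}}$, and by the $L^4$ bound also in $L^2_{\mathrm{loc}}$. For
$2\epsilon_n\leq\tau<\rho_0$, the bound on $\|\psi_n/w\|$ gives
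\[
\int_{\{\rho\leq\tau\}\subset Z_{t_n}}|\psi_n|^2\leq C\tau^2 .
\]
Hence $\psi_n\to\psi$ in $L^2(M_t)$, and $\|\psi\|=1$.

On $M_t^*$ we can now pass to the limit in the sense of distributions. We find that
$d^+a=r\mu(\psi)$, and that $D_a\psi$ is the weak $L^2$ limit of $D_{a_n}\psi_n$. If
$r>0$, the first identity gives $\psi\in L^4$. If $r=0$, then $a$ is harmonic and so
bounded. In both cases $a\psi\in L^2$, so $D\psi\in L^2$ on $M_t^*$. Removing the
cores and applying elliptic regularity gives $\psi\in L^2_1(M_t)$.
\end{proof}

\section{Proofs of the main theorems}\label{sec: proof}

\subsection{Reduction to a cubic map}
Write $\kappa=\kappa_N+\kappa_X$, with the summands supported in $N_t$ and $X$. For
$z\in\HH$ and a positive spinor $\psi$ on $(Z_t,g_\epsilon)$, set
\[
L=D+\kappa_X\beta,\qquad
\iota z=\kappa_Nz,\qquad
\Pi\psi=\|\kappa_N\|^{-2}\int\kappa_N\psi,\qquad
b(\psi)=K^{-1}\int\kappa_N\mu(\psi).
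\]
Here $K^{-1}$ is the inverse of $K$ on $\operatorname{Im}\HH$, and $\iota z$ is a
spinor of either chirality. We have $\Pi\iota=1$, and $\iota\Pi$ is an
$L^2$-orthogonal projection. Since $L\iota z=d\kappa_N\,z$, the norm of $L\iota$
tends to zero with $\epsilon$, by \eqref{eq: capacity}. Put
\[
Q(z)=\bigl(K^{-1}\mu(z)\bigr)z\qi,\qquad \lambda_t=1+\qk\cos\pi t .
\]
Note that $Q(z)\neq0$ for $z\neq0$. For $r\geq0$ and $r',\sigma\in[0,1]$, consider
\begin{align*}
\Phi_{r,r'}(\psi)&=L\psi+rc(\psi)+r'\kappa_Nb(\psi)\psi\qi,\\
\Psi_\sigma(\psi)&=L(\psi-\iota z)
+\iota\bigl((1-\sigma)\lambda_tz+\sigma Q(z)\bigr),\qquad z=\Pi\psi .
\end{align*}
These maps respect the monodromy, because $K$ commutes with conjugation by $\qi$ and
$\lambda_{t+1}=\qi\lambda_t\qi^{-1}$. They are $\Pin$-equivariant and have the form
\eqref{eq: map}, with $P$ bounded on $\cS$ uniformly in $\epsilon$. We regard them as
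parameters. Then $\Psi_0$ is linear, and $\Phi_{r,0}$ is large for $r\gg0$.

\begin{lem}\label{lem: empty}
For all sufficiently small $\epsilon$, the following parameters are empty:
\begin{enumerate}
\item $\Phi_{r,r'}$, for all $r\geq0$ and $r'\in[0,1]$ with $r+r'\geq1$;
\item $(1-\sigma)\Phi_{0,1}+\sigma\Psi_1$, for all $\sigma\in[0,1]$;
\item $\Psi_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Otherwise one of the three types has zeros $\psi_n$ with $\epsilon_n\to0$, and we
may assume that $t_n$, $r_n'$, and $\sigma_n$ converge. The uniform bound on $P$
allows us to apply Proposition~\ref{prop: limit}, which gives a limit $(a,\psi)$ on
$M_t$. The equation passes to the limit. In case (1) this is because $b(\psi_n)$ is
gauge invariant, and in cases (2) and (3) because $u_n=1$.

On $X$ the limit equation is $D\psi+rc(\psi)+\beta\psi=0$, so $\psi|_X=0$ by
Lemma~\ref{lem: generic}. Thus $\psi$ has unit norm on $N_t$. Let
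$b=K^{-1}\int_{N_t}\mu(\psi)$, regarded as a constant $1$-form. Then $d^+b=Kb$ is
constant, of length at most $1$.

In case (1), the normalized form $a+r'b$ satisfies
\[
D_{a+r'b}\psi=0,\qquad d^+(a+r'b)=r\mu(\psi)+r'Kb .
\]
By Proposition~\ref{prop: constant}, $a+r'b=0$ and $\psi$ is constant. The second
equation becomes $(r+r'\vol N_t)\mu(\psi)=0$, which is impossible.

In cases (2) and (3), let $z=\lim\Pi\psi_n$, the mean of $\psi$ on $N_t$. The limit
equations are, respectively,
\[
D_{(1-\sigma)b}\psi+\sigma Q(z)=0,\qquad D\psi+\lambda_tz=0 .
\]
By \eqref{eq: operators}, the Dirac operator in either equation preserves both the
constants and the functions of mean zero. It therefore annihilates $\psi-z$.
Proposition~\ref{prop: constant} with $r=0$ shows that $\psi-z$ is constant, so
$\psi=z$. The equations reduce to
\[
\bigl((1-\sigma)\vol N_t+\sigma\bigr)Q(z)=0,\qquad \lambda_tz=0 .
\]
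Each forces $z=0$, contradicting $\|\psi\|=1$.
\end{proof}

\subsection{The count}

\begin{prop}\label{prop: one}
We have $\nu(\cZ)=1$.
\end{prop}

\begin{proof}
Fix $\epsilon$ as in Lemma~\ref{lem: empty}. Then $\Psi_0$ is empty and linear, and
a path of empty parameters leads from $\Psi_1$ through $\Phi_{0,1}$ and
$\Phi_{1,0}$ to a large $\Phi_{r,0}$. Hence $\nu(\cZ)=\Delta(\Psi_0,\Psi_1)$. We
compute this along the path $\Psi_\sigma$.

On each fiber $\Psi_0$ is injective and of index zero, so it is an isomorphism. This
gives splittings
\[
L^2_1(S^+)=\ker\Pi\oplus\iota\HH,\qquad L^2(S^-)=L(\ker\Pi)\oplus\iota\HH ,
\]
in which $\Psi_\sigma$ is the direct sum of an isomorphism and the map
$z\mapsto(1-\sigma)\lambda_tz+\sigma Q(z)$. The first splitting is
$L^2$-orthogonal. So both the zeros and their transversality can be read off from
the latter map on the sphere $|z|=\|\kappa_N\|^{-1}$, for $t\in[0,1]$ and
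$0<\sigma<1$.

Let $\xi=z\qi z^{-1}$, a unit imaginary quaternion. The $\Pin$-orbits on the sphere
correspond to the pairs $\pm\xi$. We have $Q(z)=|z|^2(K^{-1}\xi)\xi z$. Replacing
$\sigma$ by the variable $\tau=\sigma|z|^2/(1-\sigma)\in(0,\infty)$, we get
\[
(1-\sigma)\lambda_tz+\sigma Q(z)
=-(1-\sigma)\bigl(\lambda_t\xi-\tau K^{-1}\xi\bigr)\xi z .
\]
The equation $\lambda_t\xi=\tau K^{-1}\xi$ has the four components
\begin{align*}
\xi_3\cos\pi t&=0, & (1-\tau/k_1)\xi_1-\xi_2\cos\pi t&=0,\\
(1-\tau/k_3)\xi_3&=0, & \xi_1\cos\pi t+(1-\tau/k_2)\xi_2&=0 .
\end{align*}
Since $k_1,k_2<0$, the linear system on the right has positive determinant. Thus
$\xi_1=\xi_2=0$, and the solutions are
\[
\xi=\pm\qk,\qquad t=\tfrac12,\qquad \tau=k_3 .
\]
They form a single orbit. At these points the left sides have differentials
$-\pi\xi_3\,dt$, $-\xi_3k_3^{-1}d\tau$, $(1-k_3/k_1)\,d\xi_1$, and
$(1-k_3/k_2)\,d\xi_2$. These are independent, so the orbit is cut out transversely.
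\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: spin}]
Let $f$ be the diffeomorphism constructed in Section~\ref{sec: surgery}. By
Propositions~\ref{prop: vanishing} and~\ref{prop: one}, its mapping torus $\cZ$ is a
nontrivial bundle and has no fiberwise psc metric. The first fact shows that $f$ is
not smoothly isotopic to the identity.

Suppose that $g$ and $f^*g$ lie in the same component of $\mathcal R_+(X)$. Since
$\mathcal R_+(X)$ is open in the space of metrics, they are joined by a smooth path
of psc metrics that is constant near its ends. This path defines a fiberwise psc
metric on $\cZ$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
An $\mathbb F_2$-homology $4$-sphere has $w_1=w_2=0$ and $b_1=b_2=0$, so
Theorem~\ref{thm: spin} applies. The diffeomorphism $f$ is supported in a ball, so
the Alexander trick joins it to the identity through homeomorphisms. It is therefore
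exotic. If $\mathcal R_+(X)$ contains a metric $g$, then $f^*g$ lies in another
component.
\end{proof}

\end{document}
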